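\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathbb A}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\spn}{\mathrm{sp}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}
\title{Overconvergent liftings of connections\\ with nilpotent $p$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, on a hyperbolic curve, nilpotence of the $p$-curvature and the residue formula are the only obstructions to lifting a connection in characteristic $p$ to an overconvergent algebraic connection. We also show that the overconvergent members of a family of Fuchsian equations with fixed exponents determine the generic radius of convergence of every member.
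\end{abstract}

\tableofcontents

\section*{Introduction}

Fix a complete discretely valued field $K$ of mixed characteristic $(0,p)$, with integers $O_K$ and algebraically closed residue field $k$. Let $\ol X$ be a smooth projective curve over $O_K$ with connected fibers of genus $g$, and let $D=P_1+\cdots+P_n$ be a sum of disjoint sections, where $2g-2+n>0$. Put $X:=\ol X-D$ and $\Omega:=\Omega^1_{\ol X/O_K}(D)$.

A \emph{log connection} over an $O_K$-algebra $A$ is a vector bundle $E$ on $\ol X_A$ with an $A$-linear connection $\nabla:E\to E\otimes\Omega$. Its \emph{exponents} are the roots of the characteristic polynomials of its residues. A log connection over a complete extension of $K$ is \emph{overconvergent} if it defines an overconvergent isocrystal on the special fiber of $X$. This is equivalent to the equality $R=1$, where $R$ is the generic radius of convergence (see \cite{CD}, and compare \cite[Proposition 1.7]{Sh}). We use overconvergence only in this form.

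For uncountable $k$, Shiho's cut-by-curves criterion \cite{Sh} reduces the overconvergence of an algebraic connection to the case of curves. It leaves open which connections on a curve are overconvergent. The condition $R=1$ is an infinite sequence of congruences. The first of them is the nilpotence of the $p$-curvature, which Katz \cite{Ka} proved for Gauss--Manin connections. Our first main theorem says that all the later congruences together impose no further condition on the reduction.

\begin{thm}\label{main1}
Let $(\ol E,\ol\nabla)$ be a log connection of rank $r$ over $k$. Let $\alpha_{\nu,i}\in\Z_p$ $(1\le\nu\le n,\ 1\le i\le r)$ lift its exponents at the points $P_\nu$, and assume that $\deg\ol E+\sum_{\nu,i}\alpha_{\nu,i}=0$. The following two conditions are equivalent.
\begin{enumerate}
\item For some complete extension $L$ of $K$, with residue field $\kappa$, the connection $(\ol E,\ol\nabla)\otimes_k\kappa$ lifts to a log connection over $O_L$ with exponents $\alpha_{\nu,i}$ whose generic fiber is overconvergent.
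\item The $p$-curvature of $(\ol E,\ol\nabla)$ is nilpotent.
\end{enumerate}
\end{thm}

There is no hypothesis on $p$, on the rank, on stability or on ordinariness, and the lifting of the curve is prescribed in advance. Under (2) the exponents lie in $\mathbb F_p$ and have sum $-\deg\ol E$, so the $\alpha_{\nu,i}$ exist whenever $n>0$ or $\deg\ol E=0$. A connection on $X_k$ with nilpotent $p$-curvature has regular singularities \cite{Ka}. Hence, when $X_k$ is affine, the theorem applies to every such connection.

The implication (1)$\Rightarrow$(2) is classical, and the content of the theorem is the converse. The closest earlier results concern rank two. Dwork \cite{Dw} and Mochizuki \cite{Mo} showed that there are finitely many nilpotent second order equations with given exponents; see also \cite{BW}, and \cite{JP,Wa} for higher order. Mochizuki lifted the \emph{ordinary} nilpotent indigenous bundles to $F$-crystals, on a lifting of the curve which depends on the bundle. Beukers \cite{Beu} studied the condition $R=1$ for a family of second order equations with four singular points. Nilpotence of the reduction also enters the recent work \cite{Lef} on moduli of isocrystals.

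Our proof rests on a maximum principle. Put
$$d:=r^2(g-1)+1+nr(r-1)/2,$$
the dimension of the Hitchin base. We show that, in any family of log connections with exponents in $\Z_p$, the radius $R$ is locally computed by only $d$ analytic functions wherever $R<1$. Therefore $R$ cannot have its maximum on a compact interior set of a $d$-dimensional family unless that maximum is $1$. We apply this to a deformation of $(\ol E,\ol\nabla)$ which meets the nilpotent locus in one point.

Our second main theorem concerns Dwork's accessory parameter problem. Fix a Fuchsian operator $\mathbf L_0$ of order $r$ on $(\ol X,D)$, defined over $O_K$, with exponents in $\Z_p$ (see Section 2). The operators with the same exponents form a family $\mathbf L_a$ depending on $d$ accessory parameters $a=(a_1,\dots,a_d)$. The parameter $a_j$ has a weight $w_j\in\{1,\dots,r\}$, and $\deg f$ denotes the weighted degree of $f\in K[a]$. Let $R(a)$ be the generic radius of convergence of $\mathbf L_a$, and let $\Sigma:=\{R=1\}$, a subset of the Berkovich affine space over $K$. Put $|f|_\Sigma:=\sup_\Sigma|f|$.

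\begin{thm}\label{main2}
Assume that $d>0$.
\begin{enumerate}
\item $\Sigma$ is a compact subset of the closed unit polydisc. Its reduction is exactly the finite set of $\ol a\in k^d$ for which $\mathbf L_{\ol a}$ has nilpotent $p$-curvature. The part of $\Sigma$ above each such $\ol a$ is Zariski dense in $\Af^d_K$.
\item For every point $a$ we have
$$\frac1{R(a)}=\sup_{f\in K[a]-K}\left(\frac{|f(a)|}{|f|_\Sigma}\right)^{1/\deg f}.$$
\end{enumerate}
\end{thm}

Thus $1/R$ is the non-archimedean analogue of Siciak's extremal function \cite{Si} of $\Sigma$.

Theorem \ref{main1} has two limitations. We do not know whether $L$ can be taken inside the completed algebraic closure of $K$. Also, one cannot require the lifting to have a Frobenius structure. See Remarks \ref{refined} and \ref{nofrob}.

Several ideas are borrowed. The invariant in Proposition \ref{hitchin} combines the Hitchin morphism in characteristic $p$ \cite{Mo,LP}, Berthelot's operators of higher level \cite{Bt}, and the refined radii of Xiao \cite{Xi}. Lemma \ref{perturb} is a form of the usual estimate for visible radii \cite[Chapter 6]{Ke}. Lemma \ref{dim} uses the degeneration to Higgs fields, as in \cite{LP}, and the isotropy argument of Laumon \cite{La} and Ginzburg \cite{Gi}.

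\section*{Convention}

Let $\pi$ be a uniformizer of $K$ and put $\omega:=|p|^{1/(p-1)}$. All absolute values are real valued. A complete valued field $L$ is \emph{large} if it is algebraically closed and $|L^\times|=\R_{>0}$. Every complete valued field has a large extension. Analytic spaces are those of Berkovich \cite{Be}, and $\pa Y$ is the boundary of an affinoid space $Y$ relative to the ground field.

A \emph{lattice} in a finite dimensional vector space over a valued field $F$ is a finitely generated $O_F$-submodule which spans the space. It is free and defines a norm. For a bounded additive map $\Theta$, we write $|\Theta|$ for the operator norm and put $|\Theta|_\spn:=\lim|\Theta^j|^{1/j}$. For a matrix $M$ with characteristic polynomial $T^r+\sum c_iT^{r-i}$, we put $\rho(M):=\max|c_i|^{1/i}$. This is the largest absolute value of an eigenvalue.

The $O_K$-module $H^0(\ol X,\Omega^{\otimes i}(-D))$ is free and compatible with base change. Its rank is $g$ for $i=1$ and $(2i-1)(g-1)+(i-1)n$ for $i\ge2$. The sum of these ranks for $1\le i\le r$ is $d$. We fix bases and list their members as $\eta_1,\dots,\eta_d$, where $\eta_j$ is a section of $\Omega^{\otimes w_j}(-D)$. For a $d$-tuple $a$ we put $\|a\|:=\max_j|a_j|^{1/w_j}$.

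\section{Proof of the first main theorem}

We begin by recalling the generic radius of convergence. A \emph{chart} is an affine open $U\subseteq\ol X$ meeting the special fiber, with an \'etale map $t:U\to\Af^1_{O_K}$, such that $U\cap D$ is empty or is one section $P_\nu$ cut out by $t$. Charts cover the special fiber. Put $\pa:=d/dt$ and $\pa^{[j]}:=\pa^j/j!$. Unless stated otherwise we use a chart $U\subseteq X$, and we put $\beta_j:=\eta_j/(dt)^{w_j}\in\cO(U)$.

Let $L$ be a complete extension of $K$ with residue field $\kappa$. Let $F_L$ be the completion of the function field $L(X)$ for the Gauss norm, that is, at the generic point of the special fiber. Its residue field is $\kappa(X)$, and each $\pa^{[j]}$ has norm at most $1$ on it. Every finite dimensional $K$-subspace of $\cO(U_K)$ has a basis $(b_l)$ in $\cO(U)$ with linearly independent reductions. For such elements we have
\begin{equation}\label{orth}
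\Bigl|\sum a_lb_l\Bigr|=\max|a_l|\qquad(a_l\in L).
\end{equation}

For a log connection $E$ over $L$, put $V:=E\otimes F_L$. Let $G_j$ be the matrix of $\pa^{[j]}$ in some basis of $V$. The generic radius of convergence is
$$R:=\min\{1,\ \liminf_j|G_j|^{-1/j}\}.$$
It is independent of the basis and of the chart, and it is unchanged by extension of $L$. The Leibniz rule $\pa^{[j]}(fv)=\sum_i\pa^{[j-i]}(f)\pa^{[i]}(v)$ gives
\begin{equation}\label{leib}
|\pa^{[j]}|\le\max_{i\le j}|G_i|,\qquad|\pa^{[j]}-G_j|\le\max_{i<j}|G_i|
\end{equation}
for the norm defined by the basis. By \cite[6.2.5]{Ke}, \eqref{leib} and $|j!|^{1/j}\to\omega$, we have on $V$
\begin{equation}\label{spec}
|\pa|_\spn=\omega/R=\inf_{j\ge1}\bigl(|j!|\max_{i\le j}|G_i|\bigr)^{1/j}.
\end{equation}

Our first aim is to describe $R$ in families. We need two lemmas.

\begin{lem}\label{perturb}
Let $F$ be a complete valued field of any characteristic with $|F^\times|=\R_{>0}$. Let $\Theta:F^r\to F^r$ be additive, and let $M$ be a matrix with $|\Theta-M|\le\delta$ and $|M|\le b$, where $0<\delta\le b$. Put $\rho_0:=(\delta b^{r-1})^{1/r}$ and $\rho:=\max(\rho(M),\rho_0)$. Then
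$$\max(|\Theta|_\spn,\rho_0)=\rho,$$
and there is a lattice for whose norm $\Theta$ has operator norm at most $\rho$.
\end{lem}

\begin{proof}
Take $\zeta\in F$ with $|\zeta|=\rho$. Let $|\cdot|'$ be the norm of the lattice $\sum_{i<r}(M/\zeta)^iO_F^r$. The Cayley--Hamilton theorem gives $|M|'\le\rho$. Since $\rho\le b$, we have $|v|'\le|v|\le(b/\rho)^{r-1}|v|'$. Hence
$$|\Theta-M|'\le\rho_0^r/\rho^{r-1}\le\rho,$$
so $|\Theta|'\le\rho$. This finishes the proof if $\rho=\rho_0$. If $\rho>\rho_0$, then $|\Theta-M|'<\rho=\rho(M)$. So $|\Theta^j-M^j|'<\rho^j=|M^j|'$ for all $j$, and $|\Theta|_\spn=\rho$.
\end{proof}

Assume now that $|L^\times|=\R_{>0}$ and $R<1$. If $N$ is a power of $p$, then $|N!|=\omega^{N-1}$, so
\begin{equation}\label{specN}
|\pa^{[N]}|_\spn=\omega/R^N.
\end{equation}
Let $N\ge1$ be the smallest power of $p$ for which $s:=\omega/R^N$ is greater than $1$. If $N>1$, then $R^{N/p}\ge\omega$, and hence $s\le|p|^{-1}$. Choose $\mu\in L$ with $|\mu|=1/s$ and put $\xi:=\mu\pa^{[N]}$.

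\begin{lem}\label{lattice}
There is a lattice $\Lambda\subseteq V$ which is stable under $\xi$ and under $\pa^{[j]}$ for all $j<N$.
\end{lem}

\begin{proof}
Take $s'>s$. For $j\ge0$ put $q:=\lfloor j/N\rfloor$ and choose $\zeta_j\in L$ with $|\zeta_j|=|q!|\,s'^{-q}$. Then $|\zeta_j|^{1/j}\to(\omega/s')^{1/N}<R$. So, for a basis $(e_l)$ of $V$, the vectors $v_{j,l}:=\zeta_j\pa^{[j]}e_l$ tend to zero and generate a lattice $\Lambda_0$. We have
$$\pa^{[a]}v_{j,l}=\binom{j+a}{a}\frac{\zeta_j}{\zeta_{j+a}}\,v_{j+a,l}.$$
We estimate the coefficient by counting the carries in the addition of $j$ and $a$ in base $p$.
\begin{itemize}
\item If $a=N$, the binomial has absolute value $|q+1|$, so the coefficient has absolute value $s'$.
\item If $a<N$ and $\lfloor(j+a)/N\rfloor=q$, the coefficient is integral.
\item If $a<N$ and $\lfloor(j+a)/N\rfloor=q+1$, then $N>1$ and the binomial has absolute value at most $|p(q+1)|$. So the coefficient is bounded by $|p|s'\le s'/s$.
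\end{itemize}
By the Leibniz rule, the norm of $\Lambda_0$ satisfies $|\pa^{[a]}|\le s'/s$ for $a<N$, and $|\pa^{[N]}|\le s'$.

Apply Lemma \ref{perturb} to $\Theta=\pa^{[N]}$ in a basis of $\Lambda_0$, with $\delta=s'/s$ and $b=s'$. If $s'$ is close to $s$, then $\rho_0=s's^{-1/r}<s$, and so $\rho=s$ by \eqref{specN}. We obtain a lattice $\Lambda_1$ stable under $\xi$.

Put $\Lambda:=\sum_{j<N}O_{F_L}\pa^{[j]}\Lambda_1$. It is a lattice by the Leibniz rule. Let $a,j<N$. If $a+j<N$, then $\pa^{[a]}\pa^{[j]}$ is an integer multiple of $\pa^{[a+j]}$. Otherwise $N>1$, and
$$\pa^{[a]}\pa^{[j]}\in p\Z_p\,\pa^{[a+j-N]}\pa^{[N]}\subseteq O_L\,\pa^{[a+j-N]}\xi .$$
Also $\xi$ commutes with $\pa^{[j]}$. These facts and the Leibniz rule show that $\Lambda$ has the required stability.
\end{proof}

Since $|\mu|<1$, the Leibniz rule shows that $\xi$ induces a $\kappa(X)$-\emph{linear} endomorphism $\ol\xi$ of the reduction $\ol V$ of $\Lambda$. The next proposition is where the properness of $\ol X$ is used. The number $d$ of coefficients in it does not depend on $N$.

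\begin{prop}\label{hitchin}
Assume that the exponents of $E$ lie in $\Z_p$. Let $T^r+\sum\ol c_iT^{r-i}$ be the characteristic polynomial of $\ol\xi$. Then $\ol c_i$ is a $\kappa$-linear combination of the reductions of the $\beta_j^N$ with $w_j=i$.
\end{prop}

\begin{proof}
The assertion can be checked after extending $L$, so assume that $L$ is large.

The map $v\mapsto\sum_{j<N}\pa^{[j]}(v)z^j$ from $\ol V$ to $\ol V[z]/(z^N)$ is semilinear over the ring homomorphism $\tau:\kappa(X)\to\kappa(X)[z]/(z^N)$ given by the same formula. It is the identity modulo $z$, and it commutes with $\ol\xi$. So the matrix of $\ol\xi$ is conjugate to its image under $\tau$. Hence $\pa^{[j]}\ol c_i=0$ for $0<j<N$, which means that $\ol c_i=x_i^N$ for some $x_i\in\kappa(X)$.

Let $t'$ be the coordinate of another chart, possibly meeting $D$. Then $\pa_{t'}^{[j]}$ is $(dt/dt')^j\pa^{[j]}$ plus an $O_{F_L}$-linear combination of the $\pa^{[i]}$ with $i<j$. So the same lattice $\Lambda$ serves for $t'$, and $\ol\xi$ is multiplied by $(dt/dt')^N$. Thus the rational section $x_i(dt)^i$ of $\Omega^{\otimes i}$ is independent of the chart. We must show that it is a regular section of $\Omega^{\otimes i}(-D)$.

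Let $(U,t)$ be any chart and put $\mathbf E:=\Gamma(U_L,E)$. Let $Q$ be the image of $\mathbf E\cap\Lambda$ in $\ol V$. The fraction field of $\cO(U_L)$ is dense in $F_L$, and a denominator can be scaled by a constant to have norm $1$. Hence $\Lambda$ has a basis contained in $\mathbf E$. In the same way, the dual lattice has a basis contained in $\Gamma(U_L,E^\vee)$. The first basis shows that $Q$ spans $\ol V$, and the second embeds $Q$ in $\cO(U_\kappa)^r$. So $Q$ is a projective $\cO(U_\kappa)$-module of rank $r$.

If $U\cap D$ is empty, then $\xi$ preserves $\mathbf E$, so $\ol\xi$ preserves $Q$. Hence $x_i$ is regular on $U_\kappa$.

Suppose that $U\cap D$ is cut out by $t$. Then $\xi':=t^N\xi=\mu\binom{t\pa}{N}$ preserves $\mathbf E$ and $\Lambda$. Its eigenvalues on the $L$-vector space $\mathbf E/t\mathbf E$ have the form $\mu\binom\alpha N$ with $\alpha\in\Z_p$. So its powers tend to zero on this space. Let $v\in\mathbf E\cap\Lambda$. Using an $L$-linear section of $\mathbf E\to\mathbf E/t\mathbf E$, we can write
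$$\xi'^jv=tv_1+v_2\qquad(v_1,v_2\in\mathbf E,\ |v_2|<1)$$
for large $j$, where the norm is that of $\Lambda$. Since $|t|=1$, we have $v_1\in\Lambda$. Thus $\xi'$ is nilpotent on $Q/tQ$. It follows that $(t^ix_i)^N$ is regular on $U_\kappa$ and vanishes at $t=0$. The same is then true of $t^ix_i$, as required.
\end{proof}

A log connection over the affinoid algebra of a space $Y$ has a fiber at each $y\in Y$, defined over the completed residue field $\mathcal H(y)$. We write $R(y)$ for its radius and $|\cdot|_y$ for the Gauss norm over $\mathcal H(y)$.

\begin{prop}\label{local}
Let $Y$ be an affinoid space over a large extension $L$ of $K$. Let $E$ be a log connection of rank $r$ over $\cO(Y)$ with exponents in $\Z_p$. Then $R$ is continuous on $Y$. If $R(y)<1$, there are an affinoid neighborhood $W$ of $y$, functions $f_1,\dots,f_d\in\cO(W)$ and a power $N$ of $p$ such that
$$\omega/R^N=\|(f_1,\dots,f_d)\|\quad\text{on }W.$$
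\end{prop}

\begin{proof}
Put $B:=\cO(Y)\otimes_{O_K}\cO(U)$. By \eqref{orth}, the Gauss norm of an element of $B$ is a continuous function on $Y$. Take sections $e_1,\dots,e_r$ of $E$ over $B$ which form a basis over $F_{\mathcal H(y)}$. They form a basis over $B[1/\Delta]$ for some $\Delta$ with $|\Delta|_y\ne0$. So the norms of the matrices $G_j$ are continuous near $y$. By \eqref{spec}, $R$ is lower semicontinuous. Since $R\le1$, it is continuous wherever it equals $1$. It remains to prove the second assertion.

Let $N$, $s$ and $\Lambda$ be attached to the fiber at $y$. By approximating and scaling as in the preceding proof, we can choose $e_1,\dots,e_r$ to be a basis of $\Lambda$. Then $|G_j|_y\le1$ for $j<N$, and $|G_N|_y\le s$.

Let $c_i\in B[1/\Delta]$ be the coefficients of the characteristic polynomial of $G_N$. The values of functions defined near $y$ are dense in $\mathcal H(y)$. So Proposition \ref{hitchin} gives functions $f_j$ near $y$ and a number $s_1<s$ such that
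\begin{equation}\label{approx}
\Bigl|c_i-\sum_{w_j=i}f_j\beta_j^N\Bigr|<s_1^i\qquad(1\le i\le r)
\end{equation}
at $y$. After increasing $s_1<s$, we can choose $\lambda>1$ with $\lambda s^{1-1/r}\le s_1$.

On a small neighborhood $W$ of $y$, the inequalities \eqref{approx} still hold, and we have $|G_j|\le\lambda$ for $j<N$ and $|G_N|\le\lambda s$. At each point of $W$, apply Lemma \ref{perturb} to $\pa^{[N]}$ with $\delta=\lambda$ and $b=\lambda s$. With \eqref{specN} this gives the first equality in
$$\max(\omega/R^N,s_1)=\max(\rho(G_N),s_1)=\max(\|(f_1,\dots,f_d)\|,s_1).$$
The second equality follows from \eqref{approx} and \eqref{orth}, because the $\beta_j^N$ with $w_j=i$ have linearly independent reductions. The common value at $y$ is $s>s_1$, and the right-hand side is continuous. Shrinking $W$ finishes the proof.
\end{proof}

We can now prove the maximum principle.

\begin{thm}\label{max}
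Let $Y$ be a strictly $K$-affinoid space of pure dimension at least $d$. Let $E$ be a log connection of rank $r$ over $\cO(Y)$ with exponents in $\Z_p$. Let $f\in\cO(Y)$ be non-nilpotent and let $\gamma$ be a positive rational number. Then $|f|R^\gamma$ attains its maximum at a point of $\pa Y\cup\{R=1\}$.
\end{thm}

\begin{proof}
For a large extension $L$, the map $Y_L\to Y$ is surjective and sends $\pa Y_L$ into $\pa Y$. So we may work over $L$. Let $\kappa$ be its residue field. Let $Z$ be the compact set on which the maximum is attained, and suppose that $Z$ misses $\pa Y\cup\{R=1\}$.

For $z\in Z$, take $W$ and $f_j$ as in Proposition \ref{local}, with $f$ invertible on $W$. Write $\gamma=a/b$ with positive integers $a,b$. For suitable constants $\epsilon_j\in L^\times$, the functions $\phi_j:=\epsilon_jf_j^af^{-Nbw_j}$ satisfy
\begin{equation}\label{phi}
\max_j|\phi_j|\ge1\ \text{ on }W,\qquad Z\cap W=W':=\{|\phi_1|\le1,\dots,|\phi_d|\le1\}.
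\end{equation}

Thus $Z$ is a finite union of affinoid domains. Each has a finite Shilov boundary, whose points lie over the generic points of its reduction \cite[2.4.4]{Be}. At such a point $z$, the residue field $\widetilde{\mathcal H}(z)$ has transcendence degree $\dim Y$ over $\kappa$. Among these finitely many points, choose a minimal set $\Gamma$ such that $\sup_Z|\psi|=\max_\Gamma|\psi|$ for all $\psi\in\cO(Y)$.

Fix $z\in\Gamma$, and take $W$, $W'$ and $\phi_j$ attached to $z$. Let $B\subseteq\widetilde{\mathcal H}(z)$ be the image of the ring $\cO(W')^\circ$ of power-bounded functions.

\medskip\noindent\textbf{Claim.} The fraction field of $B$ is $\widetilde{\mathcal H}(z)$, and $B$ is integral over $\kappa[\tilde\phi_1,\dots,\tilde\phi_d]$.
\medskip

By the minimality of $\Gamma$, there is $\psi_0\in\cO(Y)$ with $|\psi_0(z)|=1$ and $|\psi_0|<1$ on $\Gamma-\{z\}$. If $\psi\in\cO(Y)$ and $|\psi(z)|=1$, then $\psi\psi_0^j$ is bounded by $1$ on $Z$ for large $j$. So the residue class of $\psi(z)$ lies in $\operatorname{Frac}B$. Since $|L^\times|=\R_{>0}$, every nonzero element of $\widetilde{\mathcal H}(z)$ is a ratio of two such classes. This proves the first assertion.

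The point $z$ is not in $\pa Y$, and $W$ is a neighborhood of it. So $z\notin\pa W$ by \cite[2.5.8, 2.5.13]{Be}. This means that the image of $\cO(W)^\circ$ in $\widetilde{\mathcal H}(z)$ is $\kappa$ \cite[2.5.2]{Be}. The surjection $\cO(W)\langle T_1,\dots,T_d\rangle\to\cO(W')$ with $T_j\mapsto\phi_j$ induces an integral map on reductions \cite[\S6.3.4]{BGR}. This proves the second assertion.

Since $\dim Y\ge d$, the claim shows that $\tilde\phi_1,\dots,\tilde\phi_d$ are algebraically independent. By lying over, $B$ has a maximal ideal containing all of them. It defines a closed point of the reduction of $W'$, which lifts to a point of $W'$ \cite[2.4.4]{Be}. At that point $|\phi_j|<1$ for every $j$. This contradicts \eqref{phi}.
\end{proof}

To apply Theorem \ref{max} we need to control $R$ on the boundary. This is done by the $p$-curvature, which on a chart in characteristic $p$ is the linear operator $\pa^p$.

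\begin{lem}\label{pcurv}
\begin{enumerate}
\item Let $E$ be a log connection over $O_L$. Let $M$ be the matrix of $\pa^p$ in a basis of $E$ at the generic point of the special fiber. Then
$$\max\bigl((\omega/R)^p,|p|^{1/r}\bigr)=\max\bigl(\rho(M),|p|^{1/r}\bigr).$$
In particular, $R>\omega$ if and only if the reduction of $E$ has nilpotent $p$-curvature.
\item Consider a log connection over a field containing $k$, with exponents in $\mathbb F_p$. The $i$-th coefficient of the characteristic polynomial of $\pa^p$ is a linear combination of the reductions of the $\beta_j^p$ with $w_j=i$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may take $L$ large. We have $|M|\le1$ and $|G_j|\le1$ for $j<p$. So $|\pa^p-M|\le|p|$ by \eqref{leib}, and Lemma \ref{perturb} applies.

(2) This is well known \cite{Mo,LP}. We may take the field perfect. The $p$-curvature is horizontal and is $p$-linear in the vector field, so the coefficient comes from the $p$-th power of a section of $\Omega^{\otimes i}$. This section vanishes on $D$, because $t^p\pa^p=(t\pa)^p-t\pa$ is nilpotent on the fibers there.
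\end{proof}

\begin{prop}\label{tube}
Let $A$ be a domain which is a finite extension of $O_K[[h_1,\dots,h_d]]$. Let $E$ be a log connection of rank $r$ over $A$ with exponents in $\Z_p$. Assume that the locus in $\Spec A/\pi$ where the $p$-curvature is nilpotent consists exactly of the closed point. Then, for every nonzero $f\in A$, there are a complete extension $L$ of $K$ and a local $O_K$-homomorphism $A\to O_L$, not killing $f$, such that $E\otimes_AL$ is overconvergent.
\end{prop}

\begin{proof}
The ring $A$ is local with residue field $k$. Let $Y$ be the generic fiber of its formal spectrum \cite[\S7]{dJ}. It has pure dimension $d$ and is finite over the open unit polydisc. Each $y\in Y$ gives a local homomorphism $A\to O_{\mathcal H(y)}$. For $\varrho<1$ in $|K^\times|^{\mathbb Q}$, the set $Y_\varrho:=\{\max|h_j|\le\varrho\}$ is strictly affinoid, and $\max|h_j|=\varrho$ on $\pa Y_\varrho$.

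By Lemma \ref{pcurv}(1), we have $R>\omega$ on $Y$. We show that $R\to\omega$ uniformly as $\max|h_j|\to1$. Write the coefficients of the characteristic polynomial of the $p$-curvature of $E/\pi$ as $\sum_la_{il}b_l$ modulo $\pi$, where $a_{il}\in A$ and the $b_l$ are as in \eqref{orth}. By hypothesis the ideal $(\pi,a_{il})$ is primary to the maximal ideal, so it contains a power of each $h_j$. Hence $\max|a_{il}(y)|\to1$ uniformly as $\max|h_j(y)|\to1$.

The coefficients $c_i$ of the matrix $M$ of Lemma \ref{pcurv}(1) satisfy
$$\max(|c_i|_y,|\pi|)=\max(\max_l|a_{il}(y)|,|\pi|).$$
Thus $\rho(M)\to1$, and so $R\to\omega$.

Choose $y_0\in Y$ with $f(y_0)\ne0$. Since $R(y_0)>\omega$, there is an integer $\gamma>0$ with $|f(y_0)|R(y_0)^\gamma>\omega^\gamma$. We have $|f|\le1$ on $Y$. So, for $\varrho$ close to $1$, the point $y_0$ lies in $Y_\varrho$, and $|f|R^\gamma$ is larger at $y_0$ than anywhere on $\pa Y_\varrho$. By Theorem \ref{max}, its maximum on $Y_\varrho$ is attained at a point $y$ with $R(y)=1$. Take $L=\mathcal H(y)$.
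\end{proof}

It remains to deform $(\ol E,\ol\nabla)$ over such a ring $A$. At each $P_\nu$, choose a full flag in the fiber of $\ol E$ which is stable under the residue, with successive eigenvalues the reductions of $\alpha_{\nu,1},\dots,\alpha_{\nu,r}$. The stack of vector bundles on $\ol X$ with full flags along $D$ is algebraic and smooth over $O_K$. Choose a smooth map to it from an affine scheme $S$, of pure relative dimension $m$ over $O_K$, with a $k$-point inducing $\ol E$ and its flags. We may shrink $S$ around this point.

Let $\mathcal E$ be the resulting bundle on $\ol X_S$, and let $\mathcal P$ be its sheaf of flag-preserving endomorphisms. Let $\mathcal G\subseteq\mathcal End(\mathcal E)\otimes\Omega$ be the sheaf of sections with strictly triangular residues. The trace pairing makes $\mathcal G$ the Serre dual of $\mathcal P$. Hence $\chi(\mathcal G)=-\chi(\mathcal P)=d-1$ on each fiber.

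Let $C\to S\times\Af^1$ be the scheme of $\lambda$-connections on $\mathcal E$ whose residues preserve the flags and have successive eigenvalues $\lambda\alpha_{\nu,i}$. Here $\lambda$ is the coordinate on $\Af^1$, and a $\lambda$-connection satisfies $\nabla(fv)=f\nabla v+\lambda v\otimes df$. This scheme is of finite type. Let $\mathcal N\subseteq C_k$ be the closed subset where the linear operator $\nabla_\pa^p$ is nilpotent. We denote the fibers at $\lambda=0,1$ by subscripts. Our connection is a $k$-point $x$ of $C_1$.

\begin{lem}\label{dim}
\begin{enumerate}
\item Every irreducible component of $\Spec\widehat\cO_{C_1,x}$ has dimension at least $1+m+d$.
\item We have $\dim\mathcal N_1\le m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Represent $R\Gamma(\ol X_S,\mathcal G)$ by a complex $\mathsf d:V^0\to V^1$ of finite free modules, compatibly with base change. Connections with the prescribed residues form a torsor under $\mathcal G$. Lift its class to $v_1\in V^1$. Then $C_1$ is the subscheme $\{\mathsf dv=v_1\}$ of the vector bundle $V^0$ over $S$.

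The trace $\mathcal G\to\Omega^1_{\ol X_S/S}$ is surjective. It therefore induces a surjection
$$V^1\longrightarrow H^1(\Omega^1_{\ol X_S/S})=\cO(S)$$
which kills the image of $\mathsf d$. It sends $v_1$ to the obstruction to a connection on $\det\mathcal E$ with residues $\sum_i\alpha_{\nu,i}$. This obstruction is $\pm(\deg\ol E+\sum\alpha_{\nu,i})=0$. So $C_1$ is locally cut out by $\operatorname{rk}V^1-1$ equations in a regular scheme of dimension $1+m+\operatorname{rk}V^0$. As $\operatorname{rk}V^0-\operatorname{rk}V^1=d-1$, Krull's theorem gives (1).

(2) Let $\mathcal Z_1$ be an irreducible component of $\mathcal N_1$. Consider the map $\Af^1\times\mathcal Z_1\to\mathcal N$ given by $(\lambda,\nabla)\mapsto\lambda\nabla$. The closure of its image is irreducible of dimension $\dim\mathcal Z_1+1$ and meets $\{\lambda=0\}$. Hence $\dim\mathcal N_1\le\dim\mathcal N_0$.

The Kodaira--Spencer map $T_{S_k}\to R^1\mathrm{pr}_*\mathcal P$ is surjective. So Serre duality embeds $C_{0,k}$ as a closed subscheme of the cotangent bundle $T^*S_k$.

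Let $\mathcal Z$ be a smooth dense open subset of a reduced irreducible component of $\mathcal N_0$, and let $\theta$ be the Higgs field over it. After shrinking $\mathcal Z$, the kernels of the powers of $\theta$ form a filtration by subbundles. Two flags over a field admit a common adapted basis. So, after shrinking again, $\mathcal E$ has local bases on $\ol X_{\mathcal Z}$ adapted both to this filtration and to the flags along $D$.

The Kodaira--Spencer class of a tangent vector to $\mathcal Z$ is then represented by a cocycle $(\varphi_{ij})$ in $\mathcal P$ which preserves the filtration. Since $\theta$ strictly lowers the filtration, $\operatorname{tr}(\theta\varphi_{ij})=0$. Thus the tautological one-form of $T^*S_k$ vanishes on $\mathcal Z$, and so does its differential. This differential is nondegenerate in every characteristic. Hence $\dim\mathcal Z\le m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
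The implication (1)$\Rightarrow$(2) follows from Lemma \ref{pcurv}(1). Assume (2), so that $x\in\mathcal N_1$.

Let $A_0$ be the quotient of $\widehat\cO_{C_1,x}$ by a minimal prime. For each $i$, choose $k$-linear functionals on $\cO(U_k)$ dual to the reductions of the $\beta_j^p$ with $w_j=i$. Apply them to the $i$-th coefficient of the characteristic polynomial of the $p$-curvature over $A_0/\pi$. Lift the results to elements $h_1,\dots,h_d$ of the maximal ideal of $A_0$. By Lemma \ref{pcurv}(2), the zero set of $(\pi,h_1,\dots,h_d)$ is the nilpotent locus.

By Lemma \ref{dim}(2), there are $u_1,\dots,u_m$ such that $(\pi,h,u)$ is primary to the maximal ideal of $A_0$. So the map
$$O_K[[u_1,\dots,u_m,h_1,\dots,h_d]]\longrightarrow A_0$$
is finite. It is injective by Lemma \ref{dim}(1).

Take any $c\in(\pi O_K)^m$. Choose a prime of $A_0$ lying over the ideal $(u_1-c_1,\dots,u_m-c_m)$, and let $A$ be the quotient by this prime. Then $A$ is a finite extension of $O_K[[h]]$, and the nilpotent locus in $\Spec A/\pi$ is the closed point. Proposition \ref{tube} gives a local homomorphism $A\to O_L$ along which the universal connection becomes overconvergent. This connection has exponents $\alpha_{\nu,i}$ and reduces to $(\ol E,\ol\nabla)\otimes_k\kappa$.
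\end{proof}

\begin{rem}\label{refined}
The proof gives two refinements.

First, the overconvergent liftings are Zariski dense in each component $\Spec A_0$ of the deformation space. Indeed, a nonzero $f\in A_0$ divides a nonzero $f_0\in O_K[[u,h]]$. Choose $c$ with $f_0(c,h)\ne0$. Then $f$ is nonzero in $A$, and Proposition \ref{tube} applies to it.

Second, for every $\epsilon>0$ there is a lifting with $R>1-\epsilon$ over a \emph{finite} extension of $K$. This holds because $R$ is continuous and the classical points are dense in $Y_\varrho$.
\end{rem}

\begin{rem}\label{nofrob}
Let $n=0$, let $\ol X_k$ be ordinary, and let $\ol E$ be a line bundle of order $p$. It is a Frobenius pull-back, so it carries a connection with zero $p$-curvature. A Frobenius structure on a lifting, for a power $q$ of the absolute Frobenius, would give $\ol E^{\otimes q}\cong\ol E$. This is impossible. So the liftings in Theorem \ref{main1} cannot always be chosen to be $F$-isocrystals.
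\end{rem}

\section{Proof of the second main theorem}

We first make the family $\mathbf L_a$ precise. Fix a line bundle $\mathcal M$ on $\ol X$. A \emph{Fuchsian operator} of order $r$ is a differential operator $\mathcal M\to\mathcal M\otimes\Omega^{\otimes r}$ which locally has the form $\vartheta^r+\sum c_i\vartheta^{r-i}$. Here $\vartheta$ generates $\Omega^\vee$ and the $c_i$ are regular. Its exponents are the roots of its indicial polynomials along $D$. On $\mathbb P^1$ with $\mathcal M=\cO$, the classical interpolation formulas give such an operator over $O_K$ for any exponents in $\Z_p$ which satisfy the Fuchs relation.

Two operators with the same exponents differ by an operator of order less than $r$ whose coefficients vanish on $D$. The sheaf of these differences is filtered by order, with graded pieces $\Omega^{\otimes i}(-D)$ for $1\le i\le r$. These have no $H^1$ for $i\ge2$. So its global sections have a basis $\mathbf P_1,\dots,\mathbf P_d$, where $\mathbf P_j$ has order $r-w_j$ and symbol $\eta_j$. We put
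$$\mathbf L_a:=\mathbf L_0+\sum_ja_j\mathbf P_j.$$
On a chart $U\subseteq X$ trivializing $\mathcal M$, we have $\mathbf L_a=\pa^r+\sum c_i(a)\pa^{r-i}$ with
\begin{equation}\label{coeff}
c_i(a)-\sum_{w_j=i}a_j\beta_j\ \in\ \cO(U)+\sum_{w_j<i}\cO(U)\,a_j .
\end{equation}

Let $\mathcal D$ be the sheaf of operators generated by $\cO$ and $\Omega^\vee$. The operator $\mathbf L_a$ defines a log connection over $O_K[a]$, locally given by $\mathcal D/\mathcal D\mathbf L_a$. Its exponents lie in $\Z_p$. On $U$ it has the basis $e_l=\pa^le_0$ $(0\le l<r)$, and its radius is $R(a)$.

\begin{lem}\label{infinity}
If $\|a\|>1$, then $R(a)=\omega/\|a\|$. The nilpotent locus in $\Af^d_k$ is finite.
\end{lem}

\begin{proof}
Both facts are classical in essence (see \cite[Chapter 6]{Ke} and \cite{Dw,Mo,JP}), and one argument gives both. Work over a large field and take $\zeta$ with $|\zeta|=\|a\|$. Let $M$ be the matrix of $\pa$ in the basis $(\zeta^{-l}e_l)$. By \eqref{coeff} and \eqref{orth}, we have $|M|=\rho(M)=\|a\|$. Lemma \ref{perturb} with $\delta=1$ gives $|\pa|_\spn=\|a\|$, which is the first assertion.

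The same computation works over a large extension of the trivially valued field $k$. If the nilpotent locus were infinite, it would have a point over such a field with $\|a\|>1$. At that point $\pa^{pr}=0$, which contradicts $|\pa|_\spn=\|a\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) By Proposition \ref{local}, $R$ is continuous after extension to a large field, and hence over $K$. So $\Sigma$ is closed. By Lemma \ref{infinity} it lies in the closed unit polydisc, and it is therefore compact. By Lemma \ref{pcurv}(1), it reduces into the nilpotent locus, which is finite.

Let $\ol a$ be a point of this locus. The completion of $O_K[a]$ at $\ol a$ is a power series ring in $d$ variables, and it satisfies the hypothesis of Proposition \ref{tube}. Hence, for every nonzero $f\in O_K[a]$, there is a point of $\Sigma$ above $\ol a$ at which $f$ does not vanish.

(2) Denote the supremum by $\Phi(a)$. Taking $f=1+\pi^ja_1$ with $j$ large shows that $\Phi(a)\ge1$.

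Let $f$ be nonconstant and let $\gamma>\deg f$ be rational. By Lemma \ref{infinity}, the function $|f|R^\gamma$ tends to zero at infinity. Theorem \ref{max}, applied to large closed polydiscs, gives
$$|f(a)|\,R(a)^\gamma\le|f|_\Sigma$$
for all $a$. Letting $\gamma$ tend to $\deg f$, we obtain $\Phi(a)\le1/R(a)$.

For the opposite inequality, use the basis $(e_l)$. Give $e_l$ the degree $l$ and $a_j$ the degree $w_j$. By \eqref{coeff}, the operator $\pa$ raises degrees by at most $1$. So the entries of $G_j$ are polynomials in $a$ of degree at most $j+r$, with coefficients in $\cO(U_K)$. By \eqref{orth}, $|G_j|_a$ is the maximum of the absolute values of finitely many polynomials in $K[a]$ of degree at most $j+r$. Therefore
\begin{equation}\label{bw}
|G_j|_a\le\Phi(a)^{j+r}\sup_{b\in\Sigma}|G_j|_b .
\end{equation}

Let $\epsilon>0$. By \eqref{leib} and \eqref{spec}, each point of $\Sigma$ has a neighborhood and an integer $j_0\ge1$ such that $|\pa^{j_0}|\le(\omega(1+\epsilon))^{j_0}$ on that neighborhood. We also have $|\pa|\le1$ on $\Sigma$. Since $\Sigma$ is compact, there is a constant $c$ such that $|\pa^j|\le c(\omega(1+\epsilon))^j$ on $\Sigma$ for all $j$. As $|j!|\ge\omega^j$, it follows that
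$$\sup_{b\in\Sigma}|G_j|_b\le c(1+\epsilon)^j.$$
Together with \eqref{bw}, this gives $1/R(a)\le(1+\epsilon)\Phi(a)$. Letting $\epsilon$ tend to zero completes the proof.
\end{proof}

\begin{thebibliography}{BGR}
\bibitem[Be]{Be} V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem[Bt]{Bt} P.~Berthelot, \emph{$\mathcal D$-modules arithm\'etiques I}, Ann. Sci. \'Ecole Norm. Sup. 29 (1996).
\bibitem[Beu]{Beu} F.~Beukers, \emph{On Dwork's accessory parameter problem}, Math. Z. 241 (2002).
\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.
\bibitem[BW]{BW} I.~Bouw and S.~Wewers, \emph{Indigenous bundles with nilpotent $p$-curvature}, arXiv:math/0505275.
\bibitem[CD]{CD} G.~Christol and B.~Dwork, \emph{Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier 44 (1994).
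\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).
\bibitem[Dw]{Dw} B.~Dwork, \emph{Differential operators with nilpotent $p$-curvature}, Amer. J. Math. 112 (1990).
\bibitem[Gi]{Gi} V.~Ginzburg, \emph{The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).
\bibitem[JP]{JP} K.~Joshi and C.~Pauly, \emph{Hitchin--Mochizuki morphism, opers and Frobenius-destabilized vector bundles over curves}, arXiv:0912.3602.
\bibitem[Ka]{Ka} N.~M.~Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).
\bibitem[Ke]{Ke} K.~S.~Kedlaya, \emph{$p$-adic differential equations}, Cambridge Univ. Press, 2010.
\bibitem[LP]{LP} Y.~Laszlo and C.~Pauly, \emph{On the Hitchin morphism in positive characteristic}, Int. Math. Res. Not. (2001).
\bibitem[La]{La} G.~Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
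\bibitem[Lef]{Lef} \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.
\bibitem[Mo]{Mo} S.~Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. RIMS 32 (1996).
\bibitem[Sh]{Sh} A.~Shiho, \emph{Cut-by-curves criterion for the overconvergence of $p$-adic differential equations}, arXiv:0906.4383.
\bibitem[Si]{Si} J.~Siciak, \emph{On some extremal functions and their applications in the theory of analytic functions of several complex variables}, Trans. Amer. Math. Soc. 105 (1962).
\bibitem[Wa]{Wa} Y.~Wakabayashi, \emph{A theory of dormant opers on pointed stable curves}, arXiv:1411.1208.
\bibitem[Xi]{Xi} L.~Xiao, \emph{On the refined ramification filtrations in the equal characteristic case}, Algebra Number Theory 6 (2012).
\end{thebibliography}

\end{document}
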